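\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}

\newcommand\fk[1]{{\mathfrak #1}}
\newcommand\C[1]{{\mathcal #1}}
\newcommand\bC{{\mathbb C}}
\newcommand\bF{{\mathbb F}}
\newcommand\bR{{\mathbb R}}
\newcommand\la{\lambda}
\newcommand\vO{{\check{\mathcal O}}}
\newcommand\wti{\widetilde}
\newcommand\wht{\widehat}
\newcommand\pr[2]{\langle #1,#2\rangle}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\gr{\operatorname{gr}}
\newcommand\re{\operatorname{Re}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\conv{\operatorname{conv}}

\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{subsection}

\begin{document}

\title{THE SPHERICAL SPECTRUM OF ALGEBRAIC VARIETIES FOR SPLIT GROUPS}
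\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:1}

This paper determines the spherical part of the spectrum of
$L^2(X(\bF))$, for every split reductive group $G$ over a local field
$\bF$ of characteristic zero and every algebraic variety $X$ on which $G$
acts. The spectrum consists of Arthur representations of one $SL(2)$-type,
and contains no complementary series. For $GL(n)$ the same is proved for
the whole Plancherel measure, spherical or not. The type is read off from
the geometry of $X$. It is the same for the real, complex and $p$-adic
fields, so the Lefschetz principle which Barbasch \cite{B} found for the
spherical unitary dual also holds for the decomposition of these
$L^2$-spaces.

\medskip
Let $B=AN$ be a Borel subgroup of $G$, and $K$ a maximal compact subgroup
of $G(\bF)$, hyperspecial in the $p$-adic case. The irreducible
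representations with a $K$-fixed vector are the $L(\chi)$, with $\chi$ an
unramified character of $A(\bF)$ up to the Weyl group $W$. A real $\chi$
is an element of the dual Lie algebra $\check{\fk g}$. In \cite{B} it is
written as $\check h/2+\nu$, where $\check h$ is the neutral element of a
nilpotent orbit $\vO$ and $\nu$ centralizes the Lie triple. The unitary
parameters attached to $\vO$ form a complementary series. These are
computed in \cite{B} for the classical groups; see \cite{BCP} for the
exceptional $p$-adic groups. We say that $L(\chi)$ is an \textit{Arthur
representation of type $\vO$} if $\chi$ is the product of $\check h/2$ and
a unitary character which centralizes the triple.

Once the unitary dual is known, one wants to know which of its points occur
in harmonic analysis. For an arithmetic quotient, Arthur's conjectures allow
only the Arthur representations. Burger, Li and Sarnak \cite{BLS} showed
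that $L^2(G/H)$ lies in the automorphic spectrum when $H$ is semisimple.
Clozel \cite{Cl} drew from this circle of ideas a purely local conjecture:
induction, restriction and tensor products should carry an unramified Arthur
representation to Arthur representations of a single type. For spherical
varieties, the conjecture of Sakellaridis and Venkatesh \cite{SV} says that
the type is the principal orbit of a Levi subalgebra attached to $X$.

The following was known. Venkatesh \cite{Ve} treated Levi subgroups and
tensor products for $GL(n)$, and further cases of Clozel's conjecture are
in \cite{LR}. Sakellaridis \cite{S1}, \cite{S2} found the unramified
spectrum of $p$-adic spherical varieties, under additional hypotheses. For
general real homogeneous spaces, Harris and Oshima \cite{HO} describe the
asymptotic support of the Plancherel measure. Benoist and Kobayashi
\cite{BK1}--\cite{BK4} decide when it is tempered. Their geometric
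criterion for complex groups rests on a case by case analysis.

\medskip
The local structure theorem attaches to any $G$-variety $X$ a Levi subgroup
$M$ and a subgroup $A_0\subset A$ (section \ref{sec:2.3}). Let $\rho_M$ be
the half sum of the positive roots of $M$. It equals $\check h/2$ for the
orbit $\vO_M$ which is principal in $\check{\fk m}$. Our main result is
that the spherical spectrum of $L^2(X(\bF))$ is exactly
\[
\{\,L(\chi_{\rho_M}\xi)\ :\ \xi \text{ unitary, unramified, and trivial on }
A_0(\bF)\,\}.
\]
There is no hypothesis on the complexity of $X$, and the stabilizers need
not be reductive, unimodular or split. This gives Clozel's conjecture for
all representations induced from unitary characters of parabolic subgroups.
It also gives the sharp decay of all the matrix coefficients of
$L^2(X(\bF))$, and hence a temperedness criterion over every $\bF$.

The proof bounds $\re\chi$ from both sides. It uses neither automorphic
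forms nor the classification of the spherical unitary dual, so the
exceptional groups are included. The center of the enveloping algebra shows
that $\re\chi$ is conjugate to $\rho_M$ plus a vector orthogonal to
$\rho_M$. The harder half is that $\re\chi$ lies in the convex hull of
$W\rho_M$. It comes down to the inequality
\[
\pr{2\rho_H}{\tau}\le\pr{\rho+\rho_M^+}{\tau^+}
\]
for the dominant cocharacters $\tau$ of a reductive subgroup $H$, where
${}^+$ denotes the $G$-dominant conjugate and $M$ is attached to $G/H$. The
left side is the dimension of a projective subvariety of the affine
Grassmannian of $G$. We bound this dimension by showing that $H$ has a
semistable point on a flag variety.

Two questions are left open. We do not treat the restriction or induction
of Arthur representations whose type is not principal in a Levi subalgebra.
Outside $GL(n)$, we bound the nonspherical part of the spectrum but do not
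determine it.

\medskip
Here is an outline. Section \ref{sec:2} describes the parameters and
section \ref{sec:3} states the results. Sections \ref{sec:4} and
\ref{sec:5} prove the inequality above. Section \ref{sec:6} converts it into
a bound for Hecke operators, for arbitrary $X$. Section \ref{sec:7} proves
the bound from the other side, and with it the necessary conditions for
$L(\chi)$ to occur. Section \ref{sec:8} shows that they are sufficient.
Section \ref{sec:9} treats $GL(n)$.

\section{Description of the parameters}\label{sec:2}

\subsection{Notation}\label{sec:2.1}
Throughout, $G$ is connected, reductive and split over $\bF$. The absolute
value on $\bF$ is the normalized one, so $|z|=z\bar z$ on $\bC$. Geometric
statements are made over the algebraic closure of $\bF$, which we identify
with $\bC$ as an abstract field.

Let $\fk a^*=X^*(A)\otimes\bR$ and $\fk a=X_*(A)\otimes\bR$, identified by a
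$W$-invariant inner product. For $\la\in\fk a^*$, write $\la^+$ for the
dominant conjugate and $\conv(\la)$ for the convex hull of $W\la$. Write
$\chi_\la$ for the character $\tau(c)\mapsto|c|^{\pr\la\tau}$ of $A(\bF)$.
The real part of an unramified $\chi$ is defined by $|\chi|=\chi_{\re\chi}$.
Define $\log:A(\bF)\to\fk a$ by $\chi_\la(a)=e^{\pr\la{\log a}}$, and extend
it to $G(\bF)$ by $\log(nak)=\log a$. The Cartan projection $\kappa(g)$ is
the dominant element $\log a$ with $g\in KaK$. It satisfies
\begin{equation}\label{eq:kappa}
\|\kappa(xgy)-\kappa(g)\|\le\|\kappa(x)\|+\|\kappa(y)\|.
\end{equation}

A \textit{$G$-variety} is a smooth geometrically irreducible variety $X$
over $\bF$, with an action of $G$ and with $X(\bF)\ne\emptyset$. Then
$X(\bF)$ is Zariski dense. We denote by $\pi_X$ the representation of
$G(\bF)$ on the space $L^2(X(\bF))$ of square integrable half-densities. It
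does not change when $X$ is replaced by a dense open $G$-stable subset. An
irreducible unitary representation \textit{occurs} in $\pi_X$ if it is
weakly contained in $\pi_X$.

We use the following fact from \cite{Be}. For almost every $\pi$ in the
Plancherel decomposition of $\pi_X$, there is a nonzero continuous
$G(\bF)$-map from the smooth compactly supported half-densities to
$\pi^\infty$.

\subsection{Spherical functions}\label{sec:2.2}
For $\la\in\fk a^*$ let
\[
\varphi_\la(g)=\int_Ke^{\pr{\la+\rho}{\log(kg)}}\,dk .
\]
This function is positive and depends only on $W\la$. For dominant $\la$,
the estimates of Harish-Chandra and Macdonald give
\begin{equation}\label{eq:sph}
c\,e^{\pr{\la-\rho}{\kappa(g)}}\le\varphi_\la(g)\le
C(1+\|\kappa(g)\|)^d\,e^{\pr{\la-\rho}{\kappa(g)}}.
\end{equation}
Let $\C M$ be the set of positive, compactly supported, $K$-biinvariant
measures on $G(\bF)$. For $m\in\C M$ put $\wht m(\la)=\int\varphi_\la\,dm$.
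This is multiplicative under convolution. If $m^*$ is the image of $m$
under inversion, then $\wht{m^*}(\la)=\wht m(-\la)$.

An irreducible admissible $\pi$ is the Langlands quotient of a
representation induced from a tempered representation twisted by
$\chi_\nu$, with $\nu$ dominant. We call $\nu=\nu(\pi)$ the
\textit{exponent} of $\pi$. The exponent of $L(\chi)$ is $(\re\chi)^+$.

\begin{lemma}
Let $\la$ be dominant. If every $K$-finite matrix coefficient of $\pi$ is
bounded by a multiple of $\varphi_\la$, then $\nu(\pi)\in\conv(\la)$.
\end{lemma}

\begin{proof}
Let $J$ be the set of simple roots orthogonal to $\nu$. By Langlands' limit
formula (\cite{BW}, chapters IV and XI), some matrix coefficient has size
$e^{\pr{\nu-\rho}{tY}}$ along the ray $tY$, for each rational $Y$ which is
orthogonal to $J$ and positive on the other simple roots. So
$\pr{\la-\nu}Y\ge0$ for such $Y$, by (\ref{eq:sph}). Hence
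$\la-\nu=\sum c_\alpha\alpha$ is a combination of simple roots, with
$c_\alpha\ge0$ for $\alpha\notin J$. For $\beta\in J$ we have
$\pr{\la-\nu}{\check\beta}\ge0$. The inverse Cartan matrix of $J$ has
nonnegative entries, so $c_\beta\ge0$ as well.
\end{proof}

\subsection{The Levi subgroup of a variety}\label{sec:2.3}
We recall the local structure theorem; see \cite{BLV}, section 2 of
\cite{Kn2}, and section 4 of \cite{Ti}.

\begin{theorem}
Let $X$ be an irreducible $G$-variety over $\bC$. There is a unique
standard parabolic subgroup $P=MU$ for which $X$ contains a locally closed
$M$-stable subvariety $Z$ such that
\begin{enumerate}
\item $U\times Z\to X$ is an open immersion,
\item $[M,M]$ acts trivially on $Z$.
\end{enumerate}
Let $A_0$ be the kernel of the action of $A$ on $Z$. Then $X^*(A/A_0)$ is
the group of weights of the $B$-eigenfunctions in $\bC(X)$. If $X$ is
quasi-affine, the roots of $M$ are exactly those orthogonal to this group.
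\end{theorem}

We call $M$ the \textit{Levi subgroup of $X$}, and put
$\fk a_X^*=X^*(A/A_0)\otimes\bR$. Since $G$ is split, $M$ and $A_0$ are
defined over $\bF$. We have $\rho=\rho_M+\rho_U$, and $\rho_M$ is orthogonal
to $\rho_U$ and to $\fk a_X^*$. The longest element of the Weyl group of $M$
takes $\rho_M$ to $-\rho_M$.

\begin{lemma}\
\begin{enumerate}
\item All the orbits in a dense open subset of $X$ have Levi subgroup $M$.
\item Let $S$ be a torus and $\wti X\to X$ a $G$-equivariant principal
$S$-bundle. The Levi subgroup of $\wti X$ is $M$ for the action of $G$, and
$M\times S$ for that of $G\times S$. In the second case, the group
$\wti A_0\subset A\times S$ projects isomorphically onto $A_0$.
\item Let $Q=G_1U_1$ be a parabolic subgroup containing $H$. The Levi
subgroup of the $G$-variety $G/H$ is conjugate to that of the $G_1$-variety
$Q/H$.
\end{enumerate}
\end{lemma}

\begin{proof}
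For (1), intersect $Z$ with an orbit which meets it. For (2), take the
preimage of $Z$. The group $[M,M]$ has no characters, so it acts trivially
on the fibres. The group $A_0$ acts on each fibre through a homomorphism to
$S$, which is constant on $Z$ by the rigidity of tori. For (3), the map
$U_1^-\times Q/H\to G/H$ is a $G_1$-equivariant open immersion. So a local
structure on $Q/H$ for the opposite Borel subgroup of $G_1$ gives one on
$G/H$ for the opposite Borel subgroup of $G$, with the same Levi subgroup.
\end{proof}

\subsection{Passage to a cone}\label{sec:2.4}
By Sumihiro's theorem (see \cite{Br} for arbitrary fields), we may shrink
$X$ so that it carries an ample $G$-linearized line bundle. Let $\wti X$ be
the fibre product of the $\mathbb G_m$-bundles attached to this bundle and
to the canonical bundle. It is a principal bundle for $S=\mathbb G_m^2$.
It is quasi-affine, and it has a tautological volume form which is
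semi-invariant under $G\times S$.

The representation $\pi_X$, with $S(\bF)$ acting trivially, is weakly
contained in $\pi_{\wti X}$. To see this, choose a Borel section of
$\wti X(\bF)\to X(\bF)$ and multiply a vector of $\pi_X$ by the normalized
characteristic functions of F{\o}lner sets of $S(\bF)$.

\subsection{Examples}\label{sec:2.5}
When $H$ is reductive, the generic stabilizer of $H$ on $\fk g/\fk h$ is
conjugate to $A_0[M,M]$ (\cite{Kn1}). In the following list $2k>n$, and
$\vO_M$ is given by its partition.
\begin{description}
\item[$G$ of type A] For $X=GL(n)/GL(k)$ the generic stabilizer is
$GL(2k-n)$, and $\vO_M=(2k-n,1^{2n-2k})$.
\item[$G$ of type B, D] For $X=SO(n)/SO(k)$ it is $SO(2k-n)$. Then
$\vO_M=(2k-n-1,1^{2n-2k})$ for $n$ odd, and
$\vO_M=(2k-n-1,1^{2n-2k+1})$ for $n$ even.
\item[$G$ of type C] For $X=Sp(2n)/Sp(2k)$ it is $Sp(4k-2n)$, and
$\vO_M=(4k-2n+1,1^{4n-4k})$.
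\end{description}
None of these varieties is spherical when $n-k\ge2$.

\section{The Main Result}\label{sec:3}

In sections \ref{sec:3.1}--\ref{sec:3.3}, $X$ is any $G$-variety, and $M$
and $A_0$ are attached to it as in section \ref{sec:2.3}.

\subsection{}\label{sec:3.1}
The first theorem describes the spherical spectrum.

\begin{theorem}
An irreducible spherical unitary representation occurs in $L^2(X(\bF))$ if
and only if it is $L(\chi_{\rho_M}\xi)$, where $\xi$ is a unitary unramified
character of $A(\bF)$ which is trivial on $A_0(\bF)$.
\end{theorem}

Since $A_0\supset A\cap[M,M]$, the character $\xi$ extends to $M(\bF)$. So
$L(\chi_{\rho_M}\xi)$ is the spherical summand of the unitarily induced
representation $\Ind_P^G\xi$. It is an Arthur representation of type
$\vO_M$.

\subsection{}\label{sec:3.2}
The second theorem concerns all the representations which occur.

\begin{theorem}
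If $v,w\in L^2(X(\bF))$ transform under $K$ by the irreducible
representations $\delta,\delta'$, then
\begin{equation}\label{eq:decay}
|\pr{\pi_X(g)v}w|\le\dim\delta\,\dim\delta'\,\|v\|\,\|w\|\,
\varphi_{\rho_M}(g).
\end{equation}
Every irreducible $\pi$ which occurs has $\nu(\pi)\in\conv(\rho_M)$.
\end{theorem}

The bound is sharp, because $L(\chi_{\rho_M})$ occurs by theorem
\ref{sec:3.1}. In particular, \textit{$L^2(X(\bF))$ is tempered if and only
if $M=A$}. For $\bF=\bC$ this criterion is due to Benoist and Kobayashi
\cite{BK3}, \cite{BK4}.

\subsection{}\label{sec:3.3}
Let $G=GL(n)$. For a discrete series representation $\delta$ of
$GL(m,\bF)$, let $u(\delta,d)$ be the Speh representation of $GL(md,\bF)$.
By \cite{T} and \cite{V}, every irreducible unitary representation is
irreducibly induced,
\begin{equation}\label{eq:gl}
\pi=u(\delta_1,d_1)|\det|^{x_1}\times\dots\times
u(\delta_r,d_r)|\det|^{x_r},\qquad -\tfrac12<x_i<\tfrac12 .
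\end{equation}
Its \textit{type} $p(\pi)$ is the partition of $n$ in which each $d_i$ is
repeated $m_i$ times. It is an Arthur representation when all the $x_i$ are
zero. Let $p(M)$ be the partition given by the sizes of the blocks of $M$.

\begin{theorem}
For $G=GL(n)$, the Plancherel measure of $L^2(X(\bF))$ is concentrated on
the Arthur representations of type $p(M)$.
\end{theorem}

\subsection{}\label{sec:3.4}
We apply theorem \ref{sec:3.1} to the operations in Clozel's conjecture.
A representation $\Ind_P^G\xi$, with $\xi$ a unitary character of
$(P/[P,P])(\bF)$, is called a \textit{degenerate series}. Here $\xi$ may be
ramified. We say that a unitary representation has \textit{type $M$} if
every spherical representation weakly contained in it is an Arthur
representation of type $\vO_M$.

\begin{corollary}
Let $G'\subset G$ be split connected reductive groups.
\begin{enumerate}
\item The restriction to $G'(\bF)$ of a degenerate series $\Ind_P^G\xi$ has
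type the Levi subgroup of the $G'$-variety $G/P$.
\item The representation of $G(\bF)$ induced from a degenerate series
$\Ind_{P'}^{G'}\xi$ has type the Levi subgroup of $G/P'$.
\item The tensor product of degenerate series induced from $P_1=M_1U_1$ and
$P_2=M_2U_2$ has type the Levi subgroup $M$ of $G/P_1\times G/P_2$.
Moreover $\rho_M^+$ is the point of the dominant chamber nearest to
$\rho_{M_1}^++\rho_{M_2}^+-\rho$.
\end{enumerate}
\end{corollary}

\begin{proof}
As in section \ref{sec:2.4}, $\Ind_P^G\xi$ is weakly contained in
$\pi_{G/[P,P]}$. Restriction, induction and tensor products preserve weak
containment. So each of the three representations is weakly contained in
the $L^2$-space of a torus bundle over the variety named. Now apply lemma
\ref{sec:2.3}(2) and theorem \ref{sec:3.1}. The formula for $\rho_M^+$ is
proved in section \ref{sec:8.3}.
\end{proof}

\section{Semistable points}\label{sec:4}

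\subsection{}\label{sec:4.1}
In sections \ref{sec:4} and \ref{sec:5} we work over $\bC$. Let $H\subset G$
be a reductive subgroup, $H^0$ its identity component, and $P=MU$ the
parabolic subgroup attached to $X=G/H$.

The stabilizer in $P$ of a point of $Z$ lies between $[M,M]$ and $M$, so it
is reductive. The stabilizer in $P$ of $gH$ is isomorphic to the stabilizer
in $H$ of $g^{-1}P$. Hence \textit{the stabilizer $H_y$ is reductive for all
$y$ in a dense open subset of $G/P$}. This is the only property of $P$ used
in this section.

Let $V_P$ be the submodule of $\bigwedge\fk g$ generated by the line
$\bigwedge^{top}\fk u=\bC v$. It is irreducible, with highest weight
$2\rho_U$ and highest weight vector $v$.

\begin{proposition}
There are $g\in G$ and a homogeneous $H^0$-invariant polynomial $\phi$ of
positive degree on $V_P$ such that $\phi(gv)\ne0$.
\end{proposition}

The proof occupies the next two sections. It compares the weights of a
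cocharacter on two tangent spaces, as is done in \cite{BeK}.

\subsection{}\label{sec:4.2}
For a cocharacter $\tau$ of $H^0$, write $\fk g_j$ and $\fk h_j$ for the
subspaces of weight $j$. Let $Q(\tau)$ be the parabolic subgroup of $G$
with Lie algebra $\fk g_{\ge0}$. It has finitely many orbits $C$ on $G/P$.
By generic smoothness, the critical values of the action map
$H^0\times C\to G/P$ lie in a proper closed subvariety. This set of critical
values depends only on the $H^0$-conjugacy class of $(\tau,C)$, and there
are countably many classes. So we can choose $y=gP$ outside all these sets,
with $H_y$ reductive. Writing $T=T_y(G/P)$, we then have
\begin{equation}\label{eq:trans}
\fk h\cdot y+\fk g_{\ge0}\cdot y=T\qquad\text{for every }\tau .
\end{equation}

\subsection{}\label{sec:4.3}
Suppose that every homogeneous invariant of positive degree vanishes at
$gv$. By Kempf's theorem \cite{Ke}, there is a cocharacter $\tau$ of $H^0$
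with $\lim_{t\to0}\tau(t)gv=0$, whose parabolic subgroup in $H^0$ is
canonically attached to the line $\bC gv$. This parabolic subgroup therefore
contains the stabilizer of the line, and $\fk h_y\subset\fk h_{\ge0}$. Then
$\fk h_y\cap\fk h_{>0}$ is the Lie algebra of a normal unipotent subgroup of
the reductive group $H_y^0$. Thus
\begin{equation}\label{eq:free}
\fk h_y\cap\fk h_{>0}=0 .
\end{equation}

Filter $T$ by $T_{\ge j}=\fk g_{\ge j}\cdot y$, and put
$t_j=\dim T_{\ge j}/T_{\ge j+1}$. The line $\bC gv$ is the top exterior
power of $\fk u_y=\Ad(g)\fk u$. An invariant form on $\fk g$ identifies
$\fk u_y$ with $T^*$, and $\fk u_y\cap\fk g_{\ge j}$ with the annihilator of
$T_{\ge1-j}$. So the graded piece of $\fk u_y$ of weight $j$ has dimension
$t_{-j}$, and the lowest weight of $\tau$ which appears in $gv$ is
$-\sum_jjt_j$. Since $\tau(t)gv\to0$,
\begin{equation}\label{eq:unst}
\sum_{j>0}j\,t_j<\sum_{j>0}j\,t_{-j}.
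\end{equation}

By (\ref{eq:free}), $\fk h_{\ge j}$ injects into $T_{\ge j}$ for every
$j\ge1$. Summing the dimensions over $j$ gives
\[
\sum_{j>0}j\dim\fk h_j\le\sum_{j>0}j\,t_j .
\]
By (\ref{eq:trans}), $\fk h/\fk h_{\ge-j}$ maps onto $T/T_{\ge-j}$ for every
$j\ge0$. Summing again gives
\[
\sum_{j>0}j\,t_{-j}\le\sum_{j>0}j\dim\fk h_{-j}.
\]
As $H$ is reductive, $\dim\fk h_j=\dim\fk h_{-j}$. The last two inequalities
contradict (\ref{eq:unst}), and proposition \ref{sec:4.1} is proved.\qed

\section{Affine Grassmannian calculations}\label{sec:5}

\subsection{}\label{sec:5.1}
For a cocharacter $\tau$ of $H$, put $d_H(\tau)=\sum_{j>0}j\dim\fk h_j$.
This is $\pr{2\rho_H}\tau$ for a positive system of $H$ making $\tau$
dominant. Let $\tau^+$ be the dominant cocharacter of $A$ which is
$G$-conjugate to $\tau$.

\begin{theorem}
Let $H\subset G$ be reductive, and let $M$ be the Levi subgroup of $G/H$.
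Then, for every cocharacter $\tau$ of $H$,
\[
d_H(\tau)\le\pr{\rho+\rho_M^+}{\tau^+}.
\]
\end{theorem}

For example, equality holds for $GL(k)\subset GL(n)$ with $2k>n$ and
$\tau=(1,0,\dots,0)$; both sides are $k-1$.

\subsection{}\label{sec:5.2}
Let $\C O=\bC[[t]]$, $\C K=\bC((t))$ and $\Gr_G=G(\C K)/G(\C O)$. We use
the following facts from sections 2 and 3 of \cite{MV}.
\begin{enumerate}
\item The closure $\overline{\Gr}{}^{\tau}_G$ of the $G(\C O)$-orbit of
$t^\tau$ is an irreducible projective variety of dimension
$\pr{2\rho}{\tau^+}$.
\item $\Gr_G$ is the disjoint union of the orbits $S_\mu=N(\C K)t^\mu$,
$\mu\in X_*(A)$. If $S_\mu$ meets $\overline{\Gr}{}^{\tau}_G$, then
$\mu\in\conv(\tau^+)$.
\item $\overline{S_\mu}\setminus S_\mu$ is the union of the $S_{\mu'}$ with
$\mu-\mu'$ a nonzero sum of positive coroots. It is a hyperplane section of
$\overline{S_\mu}$ for a projective embedding.
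\end{enumerate}
The next lemma is the argument by which Mirkovi\'c and Vilonen bound the
dimension of their cycles. Such arguments are applied to spherical
varieties in \cite{SW}.

\begin{lemma}
Let $Y\subset\overline{\Gr}{}^\tau_G$ be closed and irreducible, of
dimension $d$. There are $\mu_0,\mu$ such that $Y$ meets $S_{\mu_0}$ and
$S_\mu$, and $d\le\pr\rho{\mu_0-\mu}$.
\end{lemma}

\begin{proof}
Let $S_{\mu_0}$ be the orbit which meets $Y$ in a dense subset. If $d>0$,
then $Y\setminus S_{\mu_0}$ is a hyperplane section of the projective
variety $Y$. So it has a component $Y_1$ of dimension $d-1$. The orbit
$S_{\mu_1}$ dense in $Y_1$ satisfies $\pr\rho{\mu_0-\mu_1}\ge1$ by (3).
Repeat this $d$ times and take $\mu=\mu_d$.
\end{proof}

\subsection{Proof of theorem \ref{sec:5.1}}\label{sec:5.3}
Conjugating $H$ changes neither side of the inequality. So by proposition
\ref{sec:4.1} we may assume that $\phi(v)\ne0$, where $\phi$ is an
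$H^0$-invariant of degree $e>0$.

The map $\Gr_{H^0}\to\Gr_G$ is injective on points, because
$H^0(\C K)\cap G(\C O)=H^0(\C O)$. The image $Y$ of
$\overline{\Gr}{}^\tau_{H^0}$ is therefore an irreducible projective
subvariety of $\overline{\Gr}{}^\tau_G$ of dimension $d_H(\tau)$. Take
$\mu_0$ and $\mu$ as in lemma \ref{sec:5.2}.

Since $Y$ meets $S_\mu$, there is $h\in H^0(\C K)$ of the form $nt^\mu k$,
with $n\in N(\C K)$ and $k\in G(\C O)$. The vector $v$ is fixed by $N$ and
has weight $2\rho_U$, so
\[
\phi(v)=\phi(h^{-1}v)=t^{-e\pr{2\rho_U}\mu}\,\phi(k^{-1}v).
\]
Here $\phi(v)$ is a nonzero constant and $\phi(k^{-1}v)\in\C O$. Hence
$\pr{\rho_U}\mu\ge0$. Now $\mu_0$ and $\mu$ lie in $\conv(\tau^+)$, and
$-\rho_M$ is conjugate to $\rho_M^+$. Thus
\[
d_H(\tau)\le\pr\rho{\mu_0}-\pr{\rho_M}\mu-\pr{\rho_U}\mu
\le\pr\rho{\tau^+}+\pr{\rho_M^+}{\tau^+}.\qed
\]

\section{Hecke operators}\label{sec:6}

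\subsection{}\label{sec:6.1}
We return to the local field $\bF$, and prove the following bound.

\begin{theorem}
For every $G$-variety $X$ and every $m\in\C M$,
\begin{equation}\label{eq:norm}
\|\pi_X(m)\|\le\wht m(\rho_M).
\end{equation}
The same bound holds on $L^2(G(\bF)/H(\bF))$ for every $\bF$-subgroup $H$,
with $M$ the Levi subgroup of $G/H$.
\end{theorem}

\subsection{}\label{sec:6.2}
We need two simple estimates.

\begin{lemma}[1]
Let $\la\in\fk a^*$, and let $\psi\ge0$ be continuous, compactly supported
and $K$-biinvariant. There is a constant $C$ such that for all $m\in\C M$
and all $g$,
\[
(m*\psi)(g)\le C\,\wht m(\la)\,e^{-\pr{\la+\rho}{\kappa(g)}}.
\]
\end{lemma}

\begin{proof}
Fix a compact neighborhood $\Omega$ of $1$. Choose $\psi'$ of the same kind
as $\psi$, with $\psi'(xy)\ge\psi(x)$ for all $x$ and all $y\in\Omega$. We
may assume $g=a\in A(\bF)$ with $\log a=\kappa(g)$. Then
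$\log(ay)=\kappa(g)+\log y$, and
\[
\wht m(\la)\wht{\psi'}(\la)=\int(m*\psi')(x)\,e^{\pr{\la+\rho}{\log x}}dx
\ge(m*\psi)(a)\,e^{\pr{\la+\rho}{\kappa(g)}}
\int_\Omega e^{\pr{\la+\rho}{\log y}}dy.\qedhere
\]
\end{proof}

\begin{lemma}[2]
Let $f$ be a $K$-fixed vector in a unitary representation $\pi$, and let
$\la$ be conjugate to $-\la$. Suppose there are $C,d$ such that
\[
|\pr{\pi(m)f}f|\le C(1+r)^d\,\wht m(\la)
\]
whenever $m\in\C M$ is supported in $\{\|\kappa\|\le r\}$. Then for every
$m\in\C M$, the spectral measure of $f$ for $\pi(m^**m)$ is supported in
$[0,\wht m(\la)^2]$.
\end{lemma}

\begin{proof}
Apply the hypothesis to the $n$-th convolution power of $m^**m$, whose
support has radius $O(n)$ by (\ref{eq:kappa}). The $n$-th moment of the
spectral measure is $O(n^d\,\wht m(\la)^{2n})$.
\end{proof}

\subsection{Reductive stabilizers}\label{sec:6.3}
Let $H$ be a reductive $\bF$-subgroup, and $\pi$ the representation on
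$L^2(G(\bF)/H(\bF))$. Put $\la=\rho_M^+$. Let $\psi\ge0$ be continuous,
compactly supported and $K$-biinvariant, and let
$f(g)=\int_{H(\bF)}\psi(gh)\,dh$. Suppose $m\in\C M$ is supported in
$\{\|\kappa\|\le r\}$. Convolution of $K$-biinvariant measures is
commutative, so lemma \ref{sec:6.2}(1) gives
\begin{equation}\label{eq:period}
\pr{\pi(m)f}f=\int_{H(\bF)}(m*\psi^**\psi)(h)\,dh
\le C\,\wht m(\la)\int_{\|\kappa(h)\|\le r+C}
e^{-\pr{\la+\rho}{\kappa(h)}}dh .
\end{equation}

Fix $\varpi\in\bF$ with $q=|\varpi|>1$. By the Cartan decomposition of
$H(\bF)$, there is a compact set $\Omega\subset H(\bF)$ such that $H(\bF)$
is covered by the sets $\Omega\,\tau(\varpi)\,\Omega$, where $\tau$ runs
over the cocharacters of a maximal split torus of $H$. Such a set has
volume at most $Cq^{d_H(\tau)}$. The split torus is $G(\bF)$-conjugate into
$A$. So by (\ref{eq:kappa}), $\kappa$ is within a bounded distance of
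$(\log q)\tau^+$ on this set. Its contribution to the last integral in
(\ref{eq:period}) is thus at most
\[
C\,q^{\,d_H(\tau)-\pr{\la+\rho}{\tau^+}},
\]
which is at most $C$ by theorem \ref{sec:5.1}. The number of $\tau$ which
contribute is bounded by a polynomial in $r$. So $f$ satisfies the
hypothesis of lemma \ref{sec:6.2}(2).

Any continuous, compactly supported, $K$-invariant function is dominated in
absolute value by such an $f$. As $m$ is positive, it also satisfies the
hypothesis. These functions are dense in the $K$-fixed vectors, and $\pi(m)$
is zero on the orthogonal complement. Hence $\|\pi(m)\|\le\wht m(\rho_M)$.

\subsection{Removing a unipotent radical}\label{sec:6.4}
Now let $H$ have unipotent radical $V\ne1$. By \cite{BT} there is a proper
parabolic $\bF$-subgroup $Q=G_1U_1$ with $H\subset Q$ and $V\subset U_1$. By
Mostow's theorem we may arrange that $H=RV$, with $R\subset G_1$ reductive.
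After conjugation by $G(\bF)$, $Q$ is standard. Put
\[
X_1=G_1\times^R(\fk u_1/\fk v).
\]
The following lemma is modeled on a reduction in \cite{BK2}. In its
statement and proof, groups and vector spaces stand for their
$\bF$-points, and $U_1$ acts trivially in $\pi_{X_1}$.

\begin{lemma}
The $G_1$-varieties $X_1$ and $Q/H$ are isomorphic. For every positive
finite measure $m$, the norm of $m$ on $L^2(G/H)$ is at most its norm on
$\Ind_Q^G\pi_{X_1}$.
\end{lemma}

\begin{proof}
Multiply $V$ by the terms of the descending central series of $U_1$. This
gives a chain of $R$-stable subgroups
\[
V=V_0\subset V_1\subset\dots\subset V_k=U_1,
\]
in which $V_i$ is normal in $V_{i+1}$ and $E_i=V_{i+1}/V_i$ is a vector
group. As $R$ is reductive, $\bigoplus E_i\cong\fk u_1/\fk v$. Choose
$R$-stable complements to $\fk v_i$ in $\fk v_{i+1}$. The product of their
exponentials gives an $R$-equivariant isomorphism
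$\fk u_1/\fk v\cong U_1/V$, and the first claim follows.

Put $E_{<i}=E_0\oplus\dots\oplus E_{i-1}$ and
$\pi_i=\Ind_{RV_i}^GL^2(E_{<i})$, with $V_i$ acting trivially on $E_{<i}$.
By induction in stages,
\[
\pi_i=\Ind_{RV_{i+1}}^G\big[L^2(E_{<i})\otimes L^2(E_i)\big],
\]
where $V_{i+1}$ acts on $E_i$ by translations. After a Fourier transform
on $E_i$, the group $R$ acts linearly on $E_i^*$, and $V_{i+1}$ acts by
multiplication by functions of modulus one. So $\pi_i$ is the representation
on the half-densities of $G\times^{RV_{i+1}}(E_{<i}\oplus E_i^*)$, twisted
by a cocycle of modulus one. Without the cocycle, the inverse Fourier
transform shows that this representation is $\pi_{i+1}$. In this model
$|\pi_i(m)f|\le\pi_{i+1}(m)|f|$ pointwise, so
$\|\pi_i(m)\|\le\|\pi_{i+1}(m)\|$. Finally $\pi_0=L^2(G/H)$, and $\pi_k$ is
a subrepresentation of $\Ind_Q^G\pi_{X_1}$.
\end{proof}

\subsection{Proof of theorem \ref{sec:6.1}}\label{sec:6.5}
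We use induction on $\dim G$, and begin with $G(\bF)/H(\bF)$. If $H$ is
reductive, section \ref{sec:6.3} applies. Otherwise keep the notation of
section \ref{sec:6.4}, and let $K_1=K\cap G_1(\bF)$.

Evaluation at $1$ identifies the $K$-fixed vectors of $\Ind_Q^G\pi_{X_1}$
isometrically with the $K_1$-fixed vectors of $\pi_{X_1}$. It carries the
action of $m$ to that of its constant term $m_1$. This is a positive
$K_1$-biinvariant measure on $G_1(\bF)$ with $\wht m_1=\wht m$. By the
induction hypothesis, the norm of $m_1$ is at most $\wht m(\rho_{M_1})$,
where $M_1$ is the Levi subgroup of $X_1\cong Q/H$. By lemma
\ref{sec:2.3}(3), $M_1$ is conjugate to $M$. Lemma \ref{sec:6.4} now gives
the bound for $G(\bF)/H(\bF)$.

For a general $X$, the orbits of $G(\bF)$ on $X(\bF)$ are locally closed.
So $\pi_X$ is a direct integral of the representations
$L^2(G(\bF)/G_x(\bF))$. By lemma \ref{sec:2.3}(1), $G/G_x$ has Levi subgroup
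$M$ for almost every $x$, and (\ref{eq:norm}) follows.\qed

\subsection{Proof of theorem \ref{sec:3.2}}\label{sec:6.6}
Taking for $m$ the invariant probability measure on $KgK$ gives
(\ref{eq:decay}) for $K$-fixed vectors. The general case follows by the
argument of \cite{CHH}. Let $v_1,\dots,v_s$ be an orthonormal basis of the
span of $Kv$, so that $s\le(\dim\delta)^2$. Then
$v^\sharp=(\sum|v_i|^2)^{1/2}$ is $K$-fixed, has norm $\sqrt s$, and
satisfies $|v|\le\|v\|v^\sharp$. Do the same for $w$, and use
\[
|\pr{\pi_X(g)v}w|\le\|v\|\,\|w\|\,\pr{\pi_X(g)v^\sharp}{w^\sharp}.
\]

If $e_\delta$ is the idempotent of $\delta$ and $f\in C_c(G(\bF))$, then
(\ref{eq:decay}) bounds the norm of $e_{\delta'}*f*e_\delta$ by
$\dim\delta\,\dim\delta'\int|f|\varphi_{\rho_M}$. This bound passes to any
weakly contained $\pi$. Letting $f$ approach a point mass shows that
(\ref{eq:decay}) holds for $\pi$. Lemma \ref{sec:2.2} then gives
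$\nu(\pi)\in\conv(\rho_M)$.\qed

\section{Necessary conditions for occurrence}\label{sec:7}

\subsection{}\label{sec:7.1}
In this section and the next $X$ is quasi-affine, and we work over $\bC$.
Let $\gamma$ be the Harish-Chandra isomorphism on the center $\C Z$ of
$U(\fk g)$. Let $\C J\subset\C Z$ be the ideal of the $z$ for which
$\gamma(z)$ vanishes on $\rho+\fk a_X^*$. Its zero set is
$W(\rho+\fk a^*_{X,\bC})$. The following is the elementary part of
\cite{Kn3}.

\begin{lemma}
Every $z\in\C J$ acts on $X$ by the zero differential operator.
\end{lemma}

\begin{proof}
A highest weight vector in $\bC[X]$ is $U$-invariant, so it is nonzero on
$Z$. Its weight is therefore trivial on $A_0$. Thus $z$ kills every
irreducible summand of $\bC[X]$. On a quasi-affine variety, a differential
operator which kills all regular functions is zero.
\end{proof}

\subsection{}\label{sec:7.2}
For $x\in X$, let $A_x$ be the image of the stabilizer $B_x$ in $A=B/N$.
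The determinant of $B_x$ on $T_x(Bx)$ is a character $\theta_x$ of $A_x$.
Write $A_0^0$ for the identity component of $A_0$.

\begin{lemma}
For every $x\in X$ there is $w\in W$ such that $A_x\supset wA_0^0$, and
$\theta_x-\rho$ agrees with $w\rho$ on $wA_0^0$.
\end{lemma}

\begin{proof}
Let $\mu\in X^*(A)$ be any extension of $\theta_x$. The orbit $Bx$ carries a
nowhere vanishing algebraic form $s$ of top degree with
$b\cdot s=\mu(b)^{-1}s$. Choose an open subset of $X$ in which $Bx$ is
closed. Integration against $s\wedge\bar s$ is a nonzero distribution on
this open set. For the holomorphic action of $\fk g$, it is killed by
$\fk n$ and has weight $-\mu$. So $z'\in\C Z$ acts on it by
$\gamma(z')(\rho-\mu)$.

For $z\in\C J$, the transpose $z^t$ kills all distributions by lemma
\ref{sec:7.1}. Also $\gamma(z^t)(\la)=\gamma(z)(-\la)$. Hence
$\mu-\rho\in W(\rho+\fk a_X^*)$. The elements $\mu-\rho$ are Zariski dense
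in the affine space of all $\la$ which agree with $\theta_x-\rho$ on the Lie
algebra of $A_x$. This space is irreducible, so it lies in a single
$w(\rho+\fk a_X^*)$. That is the assertion.
\end{proof}

\subsection{}\label{sec:7.3}
The two lemmas give the same restriction on $\chi$ in the archimedean and
the $p$-adic case.

\begin{proposition}
Let $X$ be a quasi-affine $G$-variety. Suppose there is a nonzero
continuous $G(\bF)$-map from the space of functions $C_c^\infty(X(\bF))$ to
$L(\chi)^\infty$. Then some $W$-conjugate of $\chi$ agrees with $\chi_\rho$
on $A_0^0(\bF)$.
\end{proposition}

\begin{proof}
Suppose $\bF$ is archimedean, and write $\chi=\chi_\la$ with
$\la\in\fk a^*_\bC$. Then $L(\chi)$ has infinitesimal character $\la$; for
$\bF=\bC$ we use the holomorphic copy of $\fk g$. It is killed by $\C J$, so
$\la\in W(\rho+\fk a_{X,\bC}^*)$.

Suppose $\bF$ is $p$-adic. Embed $L(\chi)$ in the normalized principal
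series of a conjugate $\chi'$ of $\chi$. Evaluation at $1$ gives a nonzero
distribution $\ell$ on $X(\bF)$ with
$\ell(b\cdot f)=\chi'\chi_\rho(b)\,\ell(f)$ for $b\in B(\bF)$. By theorem
6.9 of \cite{BZ}, some orbit $B(\bF)x$ carries a nonzero distribution with
the same property. This is a semi-invariant measure on the orbit. An element
$b\in B_x(\bF)$ multiplies volumes at $x$ by $|\theta_x(b)|$, so
$\chi'\chi_\rho=|\theta_x|$ on $B_x(\bF)$. The map $B_x(\bF)\to A_x(\bF)$ is
onto, because the kernel of $B_x\to A_x$ is unipotent. By lemma
\ref{sec:7.2}, $w^{-1}\chi'=\chi_\rho$ on $A_0^0(\bF)$.
\end{proof}

\subsection{Proof of the necessary condition in theorem \ref{sec:3.1}}
\label{sec:7.4}
Suppose first that $X$ is quasi-affine and has a volume form which
transforms by a character $\eta$ of $G$. Then half-densities are functions
twisted by $\chi_{\eta/2}$. By section \ref{sec:2.1} and proposition
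\ref{sec:7.3}, almost every spherical $L(\chi)$ in $\pi_X$ has a parameter
such that
\begin{equation}\label{eq:lower}
\chi=\chi_{\rho+\eta/2}\qquad\text{on }A_0^0(\bF).
\end{equation}
This is a closed condition, so it holds for every $L(\chi)$ which occurs.
Now $A_0^0$ contains the torus $A\cap[M,M]$, on which $\rho_U$ and $\eta$
vanish. Hence
\[
\re\chi=\rho_M+\mu,\qquad\mu\text{ orthogonal to the roots of }M,
\]
and $\|\re\chi\|^2=\|\rho_M\|^2+\|\mu\|^2$. On the other hand,
$\re\chi\in\conv(\rho_M)$ by theorem \ref{sec:3.2}. So $\mu=0$.

Thus $\chi=\chi_{\rho_M}\xi$ with $\xi$ unitary. By (\ref{eq:lower}), $\xi$
is positive on $A_0^0(\bF)$, and hence trivial there. The group $A_0$ is the
product of $A_0^0$ and a finite group, and an unramified character is
trivial on finite subgroups. So $\xi$ is trivial on $A_0(\bF)$.

For a general $X$, take $\wti X$ and $S$ as in section \ref{sec:2.4}. If
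$L(\chi)$ occurs in $\pi_X$, then $L(\chi\otimes1)$ occurs in $\pi_{\wti X}$
for the group $G\times S$. So, up to conjugacy, $\chi=\chi_{\rho_M}\xi$ with
$\xi\otimes1$ unitary and trivial on $\wti A_0(\bF)$. By lemma
\ref{sec:2.3}(2), $\xi$ is trivial on $A_0(\bF)$.\qed

\section{Occurrence}\label{sec:8}

\subsection{}\label{sec:8.1}
To show that all these representations occur, we degenerate $X$ to a
horospherical variety. By Sumihiro's theorem we may assume that $X$ is open
in a projective variety $\overline X$ on which $G$ acts linearly. Let $R$ be
its homogeneous coordinate ring. Let $R_{\le n}$ be the sum of the isotypic
components whose highest weight satisfies $\pr\la{2\check\rho}\le n$.
Choose homogeneous $B$-eigenfunctions $f_1,\dots,f_r$ which generate $R^N$,
with weights $\la_i$ and degrees $k_i$.

We use Popov's contraction \cite{P}. The algebra
$\bigoplus_nR_{\le n}t^n$ is finitely generated and flat over $\bF[t]$, and
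$\gr R$ is a geometrically integral algebra. The spectrum of $\gr R$ is the
closure, in $\bigoplus_iV(\la_i)^*$, of the $G$-orbits of the points
\begin{equation}\label{eq:points}
\sum_if_i(x)\,v_i .
\end{equation}
Here $x$ runs over the cone over $X$, $V(\la_i)$ is the irreducible module
of highest weight $\la_i$, and $v_i$ is a lowest weight vector of its dual.
Taking $\operatorname{Proj}$ for the grading of $R$ gives a flat family
$\C X\to\mathbb A^1$ with an action of $G$. The fibre over each $t\ne0$ is
$\overline X$, and the fibre over $0$ is $X_0=\operatorname{Proj}\gr R$.

Suppose all the $f_i(x)$ are nonzero. By theorem \ref{sec:2.3} and lemma
\ref{sec:2.3}(2), applied to the cone, the roots of $M$ are those orthogonal
to all the $\la_i$. So the common stabilizer of the lines $\bC v_i$ is the
opposite parabolic subgroup $P^-$. The stabilizer of the point
(\ref{eq:points}) of $X_0$ is cut out in $P^-$ by the characters
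$\sum n_i\la_i$ with $\sum n_ik_i=0$. These are the weights of the rational
$B$-eigenfunctions on $X$. So the stabilizer is
\[
H_0=A_0\,[P^-,P^-].
\]

It follows that $X_0$ has a smooth, dense, open, $G$-stable subset $X_0'$
on which all stabilizers are conjugate to $H_0$. It has $\bF$-points,
because $X(\bF)$ is Zariski dense in $X$. The normalizer of $H_0$ is $P^-$,
and the parabolic $\bF$-subgroups of a given type are $G(\bF)$-conjugate.
So the stabilizer of each point of $X_0'(\bF)$ is $G(\bF)$-conjugate to
$H_0$, and $\pi_{X_0'}$ is a nonzero multiple of
\begin{equation}\label{eq:horo}
L^2(G(\bF)/H_0(\bF))=\Ind_{P^-}^GL^2(A(\bF)/A_0(\bF)).
\end{equation}

\subsection{Proof of the sufficient condition in theorem \ref{sec:3.1}}
\label{sec:8.2}
Let $\C X'$ be the open subset of $\C X$ where the map to $\mathbb A^1$ is
smooth. It is $G$-stable, and it contains $X_0'$ by flatness. A continuous
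compactly supported half-density $f_0$ on $X_0'(\bF)$ extends to a
continuous compactly supported family $f_t$ of half-densities on the fibres
of $\C X'(\bF)$. The matrix coefficient $\pr{g\cdot f_t}{f_t}$ is continuous
in $(g,t)$. For $t\ne0$ it is a matrix coefficient of $\pi_X$. Hence
(\ref{eq:horo}) is weakly contained in $\pi_X$.

The representation (\ref{eq:horo}) weakly contains $\Ind_{P^-}^G\xi$ for
every unitary character $\xi$ of $A(\bF)/A_0(\bF)$. When $\xi$ is
unramified, this has $L(\chi_{\rho_M}\xi)$ as a summand. Theorem
\ref{sec:3.1} is proved.\qed

\subsection{Tensor products}\label{sec:8.3}
We prove the formula in corollary \ref{sec:3.4}(3). Put
$\la_i=\rho_{M_i}^+$, $\la=\rho_M^+$ and $\beta=\la_1+\la_2-\rho$. Let
$\la_0$ be the dominant point nearest to $\beta$. Then
$\pr\beta Y\le\pr{\la_0}Y$ for all dominant $Y$, with equality for
$Y=\la_0$. Like $\beta$, the point $\la_0$ is fixed by $-w_0$, where $w_0$
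is the longest element of $W$.

Let $X=G/P_1\times G/P_2$, and let $f$ be the $K$-fixed unit vector of
$\pi_X$ obtained from those of the two factors. Its matrix coefficient is
$\varphi_{\la_1}\varphi_{\la_2}$, and this is at most $\varphi_\la$ by
theorem \ref{sec:3.2}. By (\ref{eq:sph}), $\pr\beta Y\le\pr\la Y$ for all
dominant $Y$. Taking $Y=\la_0$ gives $\|\la_0\|\le\|\la\|$.

Again by (\ref{eq:sph}),
$\varphi_{\la_1}\varphi_{\la_2}\le C(1+\|\kappa\|)^d\varphi_{\la_0}$. By
lemma \ref{sec:6.2}(2), the spherical function of any $L(\chi)$ in the
support of the spectral measure of $f$ is bounded by $\varphi_{\la_0}$. The
other $K$-finite coefficients of $L(\chi)$ are bounded by sums of multiples
of translates of this function, hence by multiples of $\varphi_{\la_0}$.
The exponent of $L(\chi)$ is $\la$ by theorem \ref{sec:3.1}. So
$\la\in\conv(\la_0)$ by lemma \ref{sec:2.2}, and $\la=\la_0$.\qed

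\section{General linear groups}\label{sec:9}

\subsection{}\label{sec:9.1}
Let $G=GL(n)$, and identify $\fk g$ with $\fk g^*$ by the trace form. The
set
\[
\C S=G\cdot(\fk z(\fk m)+\fk u)
\]
is a closed cone. Its nilpotent elements form the closure of the Richardson
orbit of $M$, which has Jordan type the transposed partition $p(M)^t$.

For a unitary $\pi$, the partition $p(\pi)^t$ is detected as follows.
\begin{enumerate}
\item If $\bF$ is archimedean, the associated variety of the annihilator of
$\pi$ is the closure of the nilpotent orbit of type $p(\pi)^t$ (\cite{GS}).
For $\bF=\bC$ we take the annihilator in the holomorphic copy of $U(\fk g)$.
\item If $\bF$ is $p$-adic, let $e$ be the lower triangular Jordan matrix of
type $p(\pi)^t$, with blocks in the order prescribed by the highest
derivatives of $\pi$. Let $\psi$ be a nontrivial character of $\bF$. Then
$\pi^\infty$ has a nonzero functional which transforms under $N(\bF)$ by
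$\exp Y\mapsto\psi(\tr eY)$ (\cite{Z}, \cite{OS}).
\end{enumerate}
The next proposition is close to results of \cite{GSa}.

\begin{proposition}
For almost every $\pi$ in $L^2(X(\bF))$, we have $p(\pi)\ge p(M)$ in the
dominance order.
\end{proposition}

\begin{proof}
It is enough to show that the orbit of type $p(\pi)^t$ lies in $\C S$, since
transposition reverses the order.

Let $\bF$ be archimedean. Annihilators of smooth vectors can only grow
under weak containment. So by section \ref{sec:2.4} we may assume that $X$
is quasi-affine, with a semi-invariant volume form. Twisting by a character
of $G$ does not change associated varieties, so we may consider the action
on functions. Let $I$ be the kernel of the action of $U(\fk g)$ on
$\bC[G/[P^-,P^-]]$. The highest weights of $\bC[X]$ are characters of $M$, so
every irreducible summand of $\bC[X]$ also appears in $\bC[G/[P^-,P^-]]$.
Therefore $I$ acts by zero on $X$, and kills $\pi$. By \cite{BB}, the
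associated variety of $I$ is the closure of the image of the moment map of
$G/[P^-,P^-]$, which is $\C S$. Now use (1).

Let $\bF$ be $p$-adic. By section \ref{sec:2.1}, the functional in (2) gives
a nonzero equivariant distribution on $X(\bF)$. By theorem 6.9 of \cite{BZ},
there is one on some orbit $N(\bF)x$. The character must then be trivial on
the stabilizer, so $e$ is orthogonal to $\fk n\cap\fk g_x$. Hence there is
$\zeta\in\fk g_x^\perp$ with $\zeta-e\in\fk b$. This $\zeta$ is in the image
of the moment map of $T^*X$, and that image is contained in $\C S$
(\cite{Kn1}, and section 8 of \cite{Ti}). Finally
$t^2\Ad(2\check\rho(t))\zeta$ tends to $e$ as $t\to0$, so $e\in\C S$.
\end{proof}

\subsection{Proof of theorem \ref{sec:3.3}}\label{sec:9.2}
For a partition $p$, put $c(p)=\frac1{12}\sum_j(p_j^3-p_j)$. The function
$d\mapsto d^3-d$ is strictly convex for $d\ge0$, so $c$ is strictly
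increasing in the dominance order. For the standard inner product,
$\|\rho_M\|^2=c(p(M))$.

Write $\pi$ as in (\ref{eq:gl}). The coordinates of $\nu(\pi)$ are those of
the strings
\[
\Big(-\frac{d_i-1}2+x_i,\ \dots,\ \frac{d_i-1}2+x_i\Big),
\]
the $i$-th string being repeated $m_i$ times. Hence
\[
\|\nu(\pi)\|^2=c(p(\pi))+\sum_im_id_ix_i^2 .
\]
By theorem \ref{sec:3.2}, the left side is at most $c(p(M))$. By proposition
\ref{sec:9.1}, for almost every $\pi$ we have $c(p(\pi))\ge c(p(M))$, with
equality only if $p(\pi)=p(M)$. So $p(\pi)=p(M)$, and all the $x_i$ are
zero.\qed

\begin{thebibliography}{CHH}

\bibitem[B]{B} D. Barbasch, \textit{The unitary spherical spectrum for split
classical groups}, J. Inst. Math. Jussieu 9 (2010), 265--356.

\bibitem[BCP]{BCP} D. Barbasch, D. Ciubotaru, A. Pantano,
\textit{Unitarizable minimal principal series of reductive groups},
arXiv:0804.1937.

\bibitem[BeK]{BeK} P. Belkale, S. Kumar, \textit{Eigenvalue problem and a
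new product in cohomology of flag varieties}, Invent. Math. 166 (2006).

\bibitem[BK1]{BK1} Y. Benoist, T. Kobayashi, \textit{Tempered reductive
homogeneous spaces}, J. Eur. Math. Soc. 17 (2015).

\bibitem[BK2]{BK2} Y. Benoist, T. Kobayashi, \textit{Tempered homogeneous
spaces II}, in Dynamics, Geometry, Number Theory, Univ. of Chicago Press,
2022.

\bibitem[BK3]{BK3} Y. Benoist, T. Kobayashi, \textit{Tempered homogeneous
spaces III}, J. Lie Theory 31 (2021).

\bibitem[BK4]{BK4} Y. Benoist, T. Kobayashi, \textit{Tempered homogeneous
spaces IV}, J. Inst. Math. Jussieu 22 (2023).

\bibitem[Be]{Be} J. Bernstein, \textit{On the support of Plancherel
measure}, J. Geom. Phys. 5 (1988).

\bibitem[BZ]{BZ} J. Bernstein, A. Zelevinsky, \textit{Representations of the
group $GL(n,F)$ where $F$ is a non-archimedean local field}, Russian Math.
Surveys 31 (1976).

\bibitem[BT]{BT} A. Borel, J. Tits, \textit{\'El\'ements unipotents et
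sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).

\bibitem[BW]{BW} A. Borel, N. Wallach, \textit{Continuous cohomology,
discrete subgroups, and representations of reductive groups}, 2nd ed., AMS,
2000.

\bibitem[BB]{BB} W. Borho, J.-L. Brylinski, \textit{Differential operators
on homogeneous spaces I}, Invent. Math. 69 (1982).

\bibitem[Br]{Br} M. Brion, \textit{Algebraic group actions on normal
varieties}, Trans. Moscow Math. Soc. 78 (2017).

\bibitem[BLV]{BLV} M. Brion, D. Luna, T. Vust, \textit{Espaces homog\`enes
sph\'eriques}, Invent. Math. 84 (1986).

\bibitem[BLS]{BLS} M. Burger, J.-S. Li, P. Sarnak, \textit{Ramanujan duals
and automorphic spectrum}, Bull. Amer. Math. Soc. 26 (1992).

\bibitem[Cl]{Cl} L. Clozel, \textit{Combinatorial consequences of Arthur's
conjectures and the Burger--Sarnak method}, Int. Math. Res. Not. (2004).

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup, R. Howe, \textit{Almost $L^2$
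matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[GS]{GS} D. Gourevitch, S. Sahi, \textit{Annihilator varieties,
adduced representations, Whittaker functionals, and rank for unitary
representations of $GL(n)$}, Selecta Math. 19 (2013).

\bibitem[GSa]{GSa} D. Gourevitch, E. Sayag, \textit{Annihilator varieties of
distinguished modules of reductive Lie algebras}, Forum Math. Sigma 9 (2021).

\bibitem[HO]{HO} B. Harris, Y. Oshima, \textit{On the asymptotic support of
Plancherel measures for homogeneous spaces}, Duke Math. J. 173 (2024).

\bibitem[Ke]{Ke} G. Kempf, \textit{Instability in invariant theory}, Ann. of
Math. 108 (1978).

\bibitem[Kn1]{Kn1} F. Knop, \textit{Weylgruppe und Momentabbildung}, Invent.
Math. 99 (1990).

\bibitem[Kn2]{Kn2} F. Knop, \textit{The asymptotic behavior of invariant
collective motion}, Invent. Math. 116 (1994).

\bibitem[Kn3]{Kn3} F. Knop, \textit{A Harish-Chandra homomorphism for
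reductive group actions}, Ann. of Math. 140 (1994).

\bibitem[LR]{LR} E. Lapid, J. Rogawski, \textit{On a result of Venkatesh on
Clozel's conjecture}, Contemp. Math. 489 (2009).

\bibitem[MV]{MV} I. Mirkovi\'c, K. Vilonen, \textit{Geometric Langlands
duality and representations of algebraic groups over commutative rings},
Ann. of Math. 166 (2007).

\bibitem[OS]{OS} O. Offen, E. Sayag, \textit{The $SL(2)$-type and base
change}, Represent. Theory 13 (2009).

\bibitem[P]{P} V. Popov, \textit{Contraction of the actions of reductive
algebraic groups}, Math. USSR-Sb. 58 (1987).

\bibitem[S1]{S1} Y. Sakellaridis, \textit{On the unramified spectrum of
spherical varieties over $p$-adic fields}, Compos. Math. 144 (2008).

\bibitem[S2]{S2} Y. Sakellaridis, \textit{Spherical functions on spherical
varieties}, Amer. J. Math. 135 (2013).

\bibitem[SV]{SV} Y. Sakellaridis, A. Venkatesh, \textit{Periods and harmonic
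analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[SW]{SW} Y. Sakellaridis, J. Wang, \textit{Intersection complexes
and unramified $L$-factors}, J. Amer. Math. Soc. 35 (2022).

\bibitem[T]{T} M. Tadi\'c, \textit{Classification of unitary representations
in irreducible representations of general linear group (non-archimedean
case)}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Ti]{Ti} D. Timashev, \textit{Homogeneous spaces and equivariant
embeddings}, Springer, 2011.

\bibitem[Ve]{Ve} A. Venkatesh, \textit{The Burger--Sarnak method and
operations on the unitary dual of $GL(n)$}, Represent. Theory 9 (2005).

\bibitem[V]{V} D. Vogan, \textit{The unitary dual of $GL(n)$ over an
archimedean field}, Invent. Math. 83 (1986).

\bibitem[Z]{Z} A. Zelevinsky, \textit{Induced representations of reductive
$p$-adic groups II}, Ann. Sci. \'Ecole Norm. Sup. 13 (1980).

\end{thebibliography}

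\end{document}
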